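# A counterexample to the conjectures of Nucinkis and Talelli on finite-dimensional classifying spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite, two-generated, amenable torsion group of asymptotic dimension one. Its rational, Gorenstein, $\mathfrak F$- and Mackey cohomological dimensions all equal two, yet each of its actions on a finite-dimensional contractible complex has a finite orbit. It therefore has no finite-dimensional classifying space for finite or for virtually cyclic subgroups. This disproves conjectures of Nucinkis, of Talelli and of Bahlekeh–Dembegioti–Talelli, and the rational case of a conjecture of Bridson–Kropholler. We also give a finitely presented counterexample to the first three.

## 1. Introduction

Let $\underline EG$ and $\underline{\underline E}G$ be the classifying spaces of a group $G$ for its finite and its virtually cyclic subgroups. Fluch and Nucinkis [FN] proved that an elementary amenable group of finite Hirsch length, with a bound on the orders of its finite subgroups, has a finite-dimensional $\underline{\underline E}G$. Degrijse and Petrosyan [DP] removed the bound for countable groups. The Hirsch length is at most $\operatorname{cd}_{\mathbb Q}G$ [Hi]. So for countable elementary amenable groups, a homological invariant decides whether these spaces have finite-dimensional models.

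A central problem in the subject is whether such a criterion holds for all groups. The following invariants have been proposed.

* Nucinkis's dimension $\mathfrak F\mathrm{cd}\,G$. This is the least length of a resolution of $\mathbb Z$ that splits over every finite subgroup and whose terms are summands of sums of modules induced from finite subgroups.
* The Mackey dimension $\operatorname{cd}_{\mathcal M}G$ [MN]. This is the top degree of the Bredon cohomology of $\underline EG$ with Mackey functor coefficients.
* The Gorenstein projective dimension $\operatorname{Gcd}G$ of the $\mathbb ZG$-module $\mathbb Z$.

Write $\underline{\operatorname{gd}}\,G$ for the least dimension of a model for $\underline EG$. Then (see [MN, D1, SJ])
$$\operatorname{cd}_{\mathbb Q}G\le \mathfrak F\mathrm{cd}\,G\le \operatorname{cd}_{\mathcal M}G\le \underline{\operatorname{gd}}\,G,\qquad \operatorname{Gcd}G=\mathfrak F\mathrm{cd}\,G\ \text{ if }\ \mathfrak F\mathrm{cd}\,G<\infty. \tag{1}$$
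Each of the following conditions has been conjectured to be equivalent to $\underline{\operatorname{gd}}\,G<\infty$.

* **Nucinkis** [N, p. 337]: $\mathfrak F\mathrm{cd}\,G<\infty$.
* **Talelli** [T] (see also [GP]): $G$ is of *type $\Phi$*. That is, every $\mathbb ZG$-module of finite projective dimension over all finite subgroups has finite projective dimension.
* **Bahlekeh–Dembegioti–Talelli** [BDT]: $\operatorname{Gcd}G<\infty$.

**Previous results.** Nucinkis proved her conjecture when the lengths of chains of finite subgroups are bounded [N]. Related positive results are due to Kropholler–Mislin [KM], Lück [Lü] and Degrijse [D1]. In the other direction, only finite gaps in (1) were known. Examples are the groups of Leary–Nucinkis [LN], and those of Leary–Petrosyan [LP] with virtual cohomological dimension $2m$ and $\underline{\operatorname{gd}}=3m$.

Kropholler's class $\mathbf H\mathfrak F$ [K] is the smallest class that contains the finite groups and contains every group acting on a finite-dimensional contractible complex with stabilisers in the class. Groups outside it are known [A+, G, FS]. To our knowledge, none was known to have finite rational cohomological dimension.

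**Theorem A.** *There is an infinite quotient $G$ of $\mathrm{PSL}_2(\mathbb Z)$ with the following properties.*

1. *$G$ is a residually finite, amenable torsion group of asymptotic dimension one.*
2. *Every finite-dimensional contractible $G$-CW-complex has a finite orbit, and $G\notin\mathbf H\mathfrak F$. In particular, neither $\underline EG$ nor $\underline{\underline E}G$ has a finite-dimensional model.*
3. *$\operatorname{cd}_{\mathbb Q}G=\operatorname{Gcd}G=\mathfrak F\mathrm{cd}\,G=\operatorname{cd}_{\mathcal M}G=2$, and $G$ is of type $\Phi$.*
4. *$\operatorname{hd}_{\mathbb Q}G=1$, but $G$ is not a filtered colimit of groups with $\operatorname{cd}_{\mathbb Q}\le1$.*

**Theorem B.** *There is a finitely presented group $\Pi\notin\mathbf H\mathfrak F$ of type $\Phi$ with $\operatorname{cd}_{\mathcal M}\Pi\le4$.*

All three conjectures are therefore false. The value $2$ in Theorem A is optimal, because a group with $\operatorname{cd}_{\mathbb Q}\le 1$ acts on a tree with finite stabilisers [Du]. Theorem A has three further consequences.

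* Finiteness of $\mathfrak F\mathrm{cd}$ or $\operatorname{cd}_{\mathcal M}$ does not even give a proper action on a finite-dimensional contractible complex. This was listed as open in [SJ, Chapter 1].
* Elementary amenable torsion groups are locally finite [C]. So $G$ is an amenable group of finite cohomological dimension over a field that is not elementary amenable. Degrijse [D2, §1] asked whether such groups exist. Thus the criterion obtained from [FN, DP] fails for amenable groups.
* Part 4 disproves [BK, Conjecture II.1] over $\mathbb Q$.

We do not settle the torsion-free cases of these problems. Nor do we settle the Kropholler–Mislin conjecture, which assumes a proper action on a finite-dimensional contractible complex.

**Method.** We build a class of infinite groups in which certain large subsets can be made finite by passing to a quotient in the same class. Iterating gives periodic two-colourings of $G$ with finite monochromatic components, at every scale. A transfer argument turns these colourings into homological bounds. The same iteration produces many finite $2$-subgroups, which force fixed points.

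The quotient step is an elementary substitute for the Dehn filling theorem of Agol–Groves–Manning [Ag, Appendix]. It uses Haglund and Wise's labelling of paths by hyperplanes [HW], and a thickening in the spirit of Osajda [O]. The transfer is a form of Dress induction. The fixed point argument is that of [A+].

## 2. Right-angled Coxeter groups

Let $\Delta$ be a finite simplicial graph with complement $\Delta^c$. The group $W=W_\Delta$ is generated by the vertices of $\Delta$, subject to the relations that each is an involution and that adjacent vertices commute. A set $J$ of vertices generates a subgroup $W_J$. A *proper residue* is a coset $wW_J$ where $J$ omits some vertex. We use the following standard facts [Da].

A word is reduced if and only if it has no subword $sus$ in which every letter of $u$ commutes with $s$. Every word can be reduced by deleting letters. Two reduced words for the same element differ by interchanges of neighbouring commuting letters.

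A *wall* is a conjugate $r=wsw^{-1}$ of a generator $s$, called its *type*. The edge $\{w,ws\}$ of the Cayley graph is *dual* to $r$. A wall *separates* two elements if paths between them cross it an odd number of times. A geodesic crosses each wall at most once. The endpoints of the edges dual to $r$ form its *carrier* $wW_{\mathrm{st}(s)}$, where $\mathrm{st}(s)$ consists of $s$ and its neighbours. A wall *crosses* a residue if it is dual to an edge in that residue.

A *tour* is a word that is a walk in $\Delta^c$ and is a concatenation of five words, each containing every vertex.

**Lemma 2.1.** *If a reduced word for $w$ contains a tour as a subsequence, then $w\notin W_{J_1}\cdots W_{J_5}$ whenever all the $J_i$ are proper.*

*Proof.* Consecutive letters of a tour do not commute, so every reduced word for $w$ contains the tour. An element of $W_{J_1}\cdots W_{J_5}$ has a reduced word $v_1\cdots v_5$ with $v_i$ a word in $J_i$. The four cuts between the $v_i$ leave one of the five parts of the tour uncut. Hence some $J_i$ contains every vertex. ∎

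The next lemma is a version of the Magnus expansion.

**Lemma 2.2.** *For each $R\ge1$ there is a characteristic subgroup $K\le W$ of finite $2$-power index with this property: if $|w|\le R$ and $Kw$ meets a product $W_{J_1}\cdots W_{J_k}$, then $w$ lies in that product. In particular, $K$ has no nontrivial element of length at most $R$.*

*Proof.* In $\mathbb F_2W$ put $e_s=1+s$, so that $e_s^2=0$. For a reduced word $w=s_1\cdots s_m$ put $e_w=e_{s_1}\cdots e_{s_m}$. This depends only on $w$, and the corresponding product for a non-reduced word is zero. So $e_ue_w=e_{uw}$ if $|uw|=|u|+|w|$, and $e_ue_w=0$ otherwise.

Since $e_w$ is $w$ plus shorter elements, the $e_w$ form a basis. If $I$ is the augmentation ideal, then $I^{R+1}$ is spanned by the $e_w$ with $|w|>R$. Let $K=W\cap(1+I^{R+1})$. Then $W/K$ embeds in the finite $2$-group $1+I/I^{R+1}$.

If $|w|\le R$, every element of $Kw$ has $e_w$-coefficient $1$. Every element of $W_{J_1}\cdots W_{J_k}$ is a sum of elements $e_u$ with $u\in W_{J_1}\cdots W_{J_k}$. The claim follows. For the last assertion take $k=1$ and $J_1=\varnothing$. ∎

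In particular, $W$ is residually finite and its finite subgroups are $2$-groups.

## 3. Framed groups and their quotients

If a finite group $F$ acts on $\Delta$, then $W\rtimes F$ acts on the Cayley graph of $W$ by $(wf)\cdot u=wf(u)$. It permutes the walls and the proper residues. We write $o$ for the vertex $1\in W$.

**Definition 3.1.** A *framing* of a group $H$ consists of:

* an embedding $H\le W_\Delta\rtimes F$ that projects onto the finite group $F$;
* a finite generating family $X$ of $H$;
* for each $x\in X$, a nonempty word $u_x$ with $x=u_xf_x$, where $f_x\in F$.

For a positive word $p=x_1\cdots x_k$ in $X$, define the word
$$u_p=u_{x_1}\cdot f_{x_1}(u_{x_2})\cdots (f_{x_1}\cdots f_{x_{k-1}})(u_{x_k}).$$
We require the following.

* **(F1)** $\Delta^c$ is connected and has at least two vertices.
* **(F2)** Every $u_p$ is reduced.
* **(F3)** Every vertex of $\Delta$ occurs in some $u_p$.

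The word $u_p$ labels a geodesic from $o$ to $po$, so framed groups are infinite. They are also residually finite. By (F1), all carriers, edges and commutation squares are proper residues.

**Example.** Let $\Delta$ have vertices $s_0,s_1,s_2$ and no edges, and let $t$ of order $3$ permute them cyclically. Then $W\rtimes\langle t\rangle\cong\mathbb Z/2*\mathbb Z/3$. This group, $\Gamma=\mathrm{PSL}_2(\mathbb Z)$, is framed by $X=\{s_0t,s_0t^2\}$, since consecutive letters of any $u_p$ are distinct.

### Relabelling

Let $H$ be framed. Let $\mathcal R(g)$ be the set of walls separating $o$ from $go$. The set of walls that separate two points of $Ho$ is
$$\mathcal R=\bigcup_{h\in H,\ x\in X}h\mathcal R(x).$$
Let $N\le H\cap W$ be normal of finite index in $H$. Write $[r]$ for the class of $r$ in the finite set $N\backslash\mathcal R$. Walls in the same class have the same type. Let $\Delta'$ be an $H/N$-invariant graph on $N\backslash\mathcal R$ such that

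$(*)$ if two distinct walls of $\mathcal R$ cross a common commutation square, their classes are adjacent.

For $u,v\in W$, choose a path from $u$ to $v$. Let $c(u,v)\in W_{\Delta'}$ be the ordered product of the classes of the walls it crosses, ignoring walls outside $\mathcal R$. By $(*)$, this does not depend on the path. Writing $\bar g=gN$, we have
$$c(u,v)c(v,w)=c(u,w),\qquad c(gu,gv)=\bar g(c(u,v)).$$
So there is a homomorphism
$$\psi:H\to W_{\Delta'}\rtimes H/N,\qquad \psi(g)=c(o,go)\,\bar g .$$

Equip $\psi(H)$ with the generators $\psi(x)$ and with the words $u'_x$ listing the classes of the walls crossed by $u_x$. Then $u'_p$ lists the classes of the walls crossed by $u_p$. Every coset of $N$ contains a positive word, so (F3) holds. Hence $\psi(H)$ is framed once (F1) and (F2) are checked.

### Collapsing

**Proposition 3.2.** *Every framed group $H$ has a framed quotient $H^\flat$ with the following properties.*

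(a) *If $E\subseteq H$ and $Eo$ lies in a proper residue, then $E$ has finite image in $H^\flat$.*

(b) *The $H$-stabiliser of every wall has finite image in $H^\flat$.*

(c) *The finite group of the new framing is $H/N$, where $N$ has $2$-power index in $H\cap W$.*

*Proof.* We first change the generators. By (F3), each vertex occurs in some $u_p$. Replacing $p$ by a power, we may assume that $p$ maps trivially to $F$. Multiply these words together and take a high power. This gives a positive word $z$, trivial in $F$, such that $u_z$ contains a tour as a subsequence. (Tours exist by (F1).)

Replace $X$ by $\{z\}\cup\{zx:x\in X\}$. This is again a framing, and now every $F$-translate of every $u_x$ contains a tour. Let $\ell$ be the largest length of a word $u_x$.

Take $K$ from Lemma 2.2 with $R=4\ell$, and put $N=H\cap K$. Join two distinct classes in $N\backslash\mathcal R$ if they have representatives that cross a common proper residue. This graph $\Delta'$ is invariant and satisfies $(*)$. Let $H^\flat=\psi(H)$.

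Consider the geodesic $w_0,\dots,w_m$ labelled by some $u_p$. Let $r_i$ be the wall dual to $\{w_{i-1},w_i\}$.

*Claim. If $1\le i$ and $j=i+2\ell\le m$, then $[r_i]$ and $[r_j]$ are at distance at least $3$ in $\Delta'$.*

Suppose not. Then there are $r\in\mathcal R$, $\nu\in N$ and proper residues $C_1,C_2$ such that $r_i$ and $r$ cross $C_1$, while $r$ and $\nu\cdot r_j$ cross $C_2$. Consecutive members of the list
$$\text{carrier}(r_i),\quad C_1,\quad \text{carrier}(r),\quad C_2,\quad \text{carrier}(\nu\cdot r_j)$$
intersect. The first contains $w_i$ and the last contains $\nu w_j$. So $w_i^{-1}\nu w_j$ lies in a product $W_{J_1}\cdots W_{J_5}$ with all five sets proper.

This element belongs to $Kw_i^{-1}w_j$, and $|w_i^{-1}w_j|=2\ell$. By Lemma 2.2, $w_i^{-1}w_j$ lies in the same product. But a subword of $u_p$ of length $2\ell$ contains a whole translate of some $u_x$, and hence a tour. This contradicts Lemma 2.1 and proves the claim.

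By the claim, $\Delta'$ has two vertices at distance at least $3$. They are joined in the complement, and every other vertex is joined there to at least one of them. This proves (F1).

Suppose that $[r_1]\cdots[r_m]$ is not reduced. Then $[r_i]=[r_j]$ for some $i<j$, and all letters between them commute with $[r_i]$. The claim forces $j-i<2\ell$. Since $r_j$ is an $N$-conjugate of $r_i$, we have $r_ir_j\in K$. But $r_i\ne r_j$, and $w_{i-1}^{-1}r_ir_jw_{i-1}$ has length at most $2(j-i)<R$. This contradicts Lemma 2.2 and proves (F2).

The classes of the walls of $\mathcal R$ crossing a fixed proper residue commute pairwise, so they generate a finite group. Therefore $c(u,v)$ takes finitely many values as $u,v$ range over that residue. This gives (a).

If $g$ stabilises a wall and $u$ lies in its carrier, then so does $gu$. For fixed $u$, each factor of
$$c(o,go)=c(o,u)\;c(u,gu)\;\bar g(c(u,o))$$
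takes finitely many values. This gives (b). Part (c) holds by the choice of $K$. ∎

Let $\Lambda\le H$ have finite index. Call $E\subseteq H$ **$\Lambda$-thin** if, for some $r\in\mathcal R$, no wall in the orbit $\Lambda\cdot r$ separates two points of $Eo$. A $\Lambda$-thin set is $N$-thin for every finite-index $N\le\Lambda$.

**Proposition 3.3.** *Let $H$ be framed, and let $N\le H\cap W$ be normal of finite index in $H$. There is a framed quotient $H'$ in which every $N$-thin set has finite image. The map $H\to H/N$ factors through the finite group $F'$ of its framing, and $\ker(F'\to H/N)$ is a $2$-group.*

*Proof.* Relabel using the graph $\Delta'$ on $N\backslash\mathcal R$ in which two classes are adjacent when their types are adjacent. Condition $(*)$ holds.

The type map $\Delta'\to\Delta$ is onto by (F3). Any two vertices whose types are adjacent in $\Delta^c$ are adjacent in $(\Delta')^c$, so (F1) holds. The type map induces a homomorphism $W_{\Delta'}\to W$ taking $u'_p$ to $u_p$ letter by letter, so (F2) holds. Thus $\psi(H)$ is framed, with finite group $H/N$.

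Suppose $E$ is $N$-thin, as witnessed by $r$. For $g,g'\in E$, the element $c(go,g'o)$, computed along a geodesic, does not involve $[r]$. So $\psi(E)$ moves the new base point within a single proper residue. Take $H'=\psi(H)^\flat$ and apply Proposition 3.2. ∎

## 4. Finding thin sets

Let $S$ be a finite symmetric subset of a group $H$. A subset is *$S$-connected* if any two of its elements are joined within it by steps $g\mapsto gs$ with $s\in S$. This defines the *$S$-components* of any subset. If $U=\Lambda U$ for a finite-index subgroup $\Lambda$, the *density* of $U$ is $|\Lambda\backslash U|/[H:\Lambda]$.

For a framed group $H$, fix $H^\flat$ and put $L=\ker(H\to H^\flat)$. Write $E^\flat$ for the image of a subset $E$.

**Lemma 4.1.** *Let $H$ be framed and $S\subseteq H$ finite and symmetric. There is a constant $D$ such that the following hold for every finite-index subgroup $\Lambda\supseteq L$.*

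(a) *If $\Lambda$ is normal and $[H:\langle S\rangle\Lambda]>D$, then $\langle S\rangle$ is $\Lambda$-thin.*

(b) *If $[H:\Lambda]>D^2$, there is a set $U=\Lambda U$ of density at most $D/[H:\Lambda]$ such that all $S$-components of $U$ and of $H\smallsetminus U$ are $\Lambda$-thin.*

*Proof.* Fix $r\in\mathcal R$ and put
$$B=\{g\in H: r\in g\mathcal R(s)\text{ for some }s\in S\}.$$
This is a finite union of cosets of the stabiliser of $r$. So $D=|B^\flat|$ is finite by Proposition 3.2(b).

Let $h\in H$. If a wall in $\Lambda h\cdot r$ separates $go$ from $gso$ for some $s\in S$, then $g\in\Lambda hB$. Hence:

> an $S$-connected set that is disjoint from some $\Lambda hB$ is $\Lambda$-thin.

(a) The set $\Lambda\langle S\rangle B^{-1}$ is a union of at most $D$ cosets of $\Lambda\langle S\rangle$. Choose $h$ outside it. Then $\langle S\rangle$ is disjoint from $\Lambda hB$.

(b) Let $U=\Lambda B$, a union of at most $D$ cosets of $\Lambda$. The components of $H\smallsetminus U$ are thin, using $h=1$. The set $\Lambda BB^{-1}$ is a union of at most $D^2$ cosets. Choose $h$ outside it. Then $U$ is disjoint from $\Lambda hB$, so its components are also thin. ∎

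We use a theorem of Antolín and Minasyan [AM]: *every non-abelian subgroup of a finitely generated right-angled Artin group maps onto the free group of rank two.*

**Lemma 4.2.** *Every framed quotient $H$ of $\Gamma=\mathrm{PSL}_2(\mathbb Z)$ has a finite-index subgroup that maps onto the free group of rank two.*

*Proof.* Let $A_\Delta$ be the right-angled Artin group with generators $a_s$. Let $\epsilon_s$ be the automorphism that inverts $a_s$ and fixes the other generators. The map $s\mapsto a_s\epsilon_s$ embeds $W$ in $A_\Delta\rtimes(\mathbb Z/2)^\Delta$, with left inverse $a_s\mapsto s$, $\epsilon_s\mapsto1$. So $H$ has a finite-index subgroup that embeds in $A_\Delta$. It remains to show that $H$ is not virtually abelian.

Otherwise, choose a virtually abelian framed quotient $H$ of $\Gamma$ of least Hirsch length. An infinite virtually cyclic group maps onto $\mathbb Z$ or $D_\infty$, whereas $\Gamma^{\mathrm{ab}}=\mathbb Z/6$. So $H^\flat$ has a normal subgroup $\mathbb Z^d$ of finite index with $d\ge2$.

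Let $a\in H$ have infinite order, and let $\Lambda\le H$ be the preimage of $m\mathbb Z^d$. Then $[H:\langle a\rangle\Lambda]\ge m^{d-1}$. For large $m$, Lemma 4.1(a) shows that $\langle a\rangle$ is $\Lambda$-thin. Proposition 3.3, with $N=\Lambda\cap W$, now gives a framed quotient of smaller Hirsch length. This is a contradiction. ∎

## 5. The construction

Fix a finite generating set of $\Gamma$. Let $S_n$ denote the ball of radius $n$, or its image in a quotient. Let $\Theta_n$ be the intersection of all subgroups of index at most $n$ in $\Gamma$. For $n\ge1$, consider two conditions on a quotient $Q$ of $\Gamma$.

**$(A_n)$** There are a prime $q>n$ and an affine action of $Q$ on a finite-dimensional affine space $\Omega$ over $\mathbb F_q$ with the following property. For each $\omega\in\Omega$ there is a set $U=Q_\omega U\subseteq Q$ of density at most $1/n$ such that all $S_n$-components of $U$ and of $Q\smallsetminus U$ are finite.

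**$(B_n)$** There is a finite set $Y\subseteq\Theta_n$ that generates a finite-index subgroup of $Q$, and any $n$ or fewer elements of $Y$ generate a finite $2$-subgroup of $Q$.

Both conditions become stronger as $n$ grows. Condition $(B_n)$ passes to quotients. Condition $(A_n)$ passes to any quotient through which the action on $\Omega$ factors. Indeed, $U$ is then a union of cosets of the kernel, and by path lifting the new components are images of the old ones.

**Proposition 5.1.** *Let $H$ be a framed quotient of $\Gamma$ with finite group $F$, and let $n\ge1$. There is a framed quotient $H'$ of $H$, with finite group $F'$, such that:*

1. *$H\to F$ factors through $F'$, and elements of $S_n$ that are nontrivial in $H$ are nontrivial in $F'$;*
2. *$H'$ satisfies $(A_n)$, with an action that factors through $F'$;*
3. *$H'$ satisfies $(B_n)$;*
4. *every element of $S_n$ has finite order in $H'$.*

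*Proof.* **The affine space.** Let $D$ be the constant of Lemma 4.1 for $S_n$. Choose a prime $q>\max(n,nD,D^2)$. By Lemma 4.2 there are a finite-index subgroup $M\le H^\flat$ and an epimorphism $\chi:M\to\mathbb F_q$. Let
$$\Omega=\{\phi:H^\flat\to\mathbb F_q\ :\ \phi(mg)=\chi(m)+\phi(g)\text{ for all }m\in M,\ g\in H^\flat\}.$$
This is an affine space of dimension $[H^\flat:M]$, and $H^\flat$ acts on it affinely by $(h\phi)(g)=\phi(gh)$. Since $(m\phi)(1)=\chi(m)+\phi(1)$, every orbit has at least $q$ points.

Apply Lemma 4.1(b) to each stabiliser $H_\omega$. We obtain sets $U_\omega=H_\omega U_\omega$ of density at most $1/n$. The $S_n$-components of $U_\omega$ and of its complement are $H_\omega$-thin.

**The subgroups to be made finite.** Choose a finite-index normal subgroup $\Lambda$ of $H$ such that:

* $\Lambda$ lies in $W$ and in the image of $\Theta_n$, and acts trivially on $\Omega$;
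* $\Lambda\cap S_n=\{1\}$;
* $\Lambda^\flat$ maps onto $\mathbb Z^{n+1}$.

Each requirement passes to smaller finite-index subgroups. They can be met by residual finiteness and by Lemma 4.2 applied to $H^\flat$.

Let $Y$ be a finite generating set of $\Lambda$. Let $\mathcal A$ be the finite collection consisting of the subgroups generated by at most $n$ elements of $Y$ and the cyclic subgroups generated by elements of $S_n$.

Put $N=\Lambda^{2^k}[\Lambda,\Lambda]$, a finite-index normal subgroup of $H$. The group $\Lambda^\flat/N^\flat$ maps onto $(\mathbb Z/2^k)^{n+1}$. For $A\in\mathcal A$, the group $A^\flat\cap\Lambda^\flat$ is generated by at most $n$ elements. Therefore
$$[H:ANL]\ \ge\ [\Lambda^\flat:(A^\flat\cap\Lambda^\flat)N^\flat]\ \ge\ 2^k .$$
For large $k$, Lemma 4.1(a) shows that every $A\in\mathcal A$ is $NL$-thin, and hence $N$-thin. The components found above are also $N$-thin, because $N\le H_\omega$.

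**The quotient.** Take $H'$ from Proposition 3.3. Since $F'$ maps onto $H/N$, statements 1, 2 and 4 follow. The image of $\Lambda$ in $F'$ is a $2$-group, and finite subgroups of right-angled Coxeter groups are $2$-groups. So every finite subgroup of the image of $\Lambda$ in $H'$ is a $2$-group. Lifting $Y$ to $\Theta_n$ gives statement 3. ∎

Put $H_1=\Gamma$, and obtain $H_{n+1}$ by applying Proposition 5.1 to $H_n$ and $n$. Define
$$G=\varinjlim H_n .$$
If $G$ were finite, its finitely many defining relations would hold in some $H_n$. Every $H_n$ is infinite, so $G$ is infinite.

By statement 1, the finite groups of all the framings are quotients of $G$, and $G$ is residually finite. By statement 4, $G$ is a torsion group. By statements 2 and 3, $G$ satisfies $(A_n)$ and $(B_n)$ for all $n$.

Sections 6 and 7 use only that $G$ is an infinite quotient of $\Gamma$ satisfying all the $(A_n)$ and $(B_n)$.

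## 6. Geometry and fixed points

**Asymptotic dimension.** In $(A_n)$, the components fall into finitely many $G_\omega$-orbits, so their diameters are uniformly bounded. Distinct components of $U$ are at distance greater than $n$, and the same holds for $G\smallsetminus U$. Thus $\operatorname{asdim}G\le1$. Equality holds because $G$ is infinite and finitely generated.

**Amenability.** Take $U$ from $(A_n)$ with $n\ge2$. Consider the finite Schreier graph $G_\omega\backslash G$ for $S_1$. Let $\bar U$ be the image of $U$, and let $V$ be the set of remaining vertices. At most $|S_1||\bar U|\le|S_1||V|/(n-1)$ edges leave $V$. So some component $C$ of $V$ has at most $|S_1||C|/(n-1)$ outgoing edges.

An $S_1$-component $\tilde C$ of $G\smallsetminus U$ above $C$ is finite and covers $C$. It therefore has at most $|S_1||\tilde C|/(n-1)$ outgoing edges. These sets form a Følner sequence. This completes the proof of Theorem A(1).

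**Lemma 6.1** (compare [A+]). *Let $\Lambda$ be generated by a finite set $Y$, any $d+1$ or fewer elements of which generate a finite $2$-group. Then $\Lambda$ fixes a point in every contractible $\Lambda$-CW-complex $\Sigma$ of dimension at most $d$.*

*Proof.* Use reduced homology over $\mathbb F_2$, so that the empty set has nonzero homology in degree $-1$. For nonempty $I\subseteq Y$, let $\Sigma^I$ be the common fixed set. By Smith theory, $\Sigma^I$ is acyclic when $|I|\le d+1$.

Suppose some $\Sigma^I$ is not acyclic, and take $I$ minimal. Then $|I|\ge d+2$, and Mayer–Vietoris gives
$$\tilde H_j(\Sigma^I)\cong\tilde H_{j+|I|-1}\Big(\bigcup_{y\in I}\Sigma^y\Big)\qquad(j\ge-1).$$
The degree on the right is at least $d$. A subcomplex of an acyclic complex of dimension at most $d$ has no reduced homology in these degrees. This is a contradiction. So $\Sigma^Y$ is acyclic, and in particular nonempty. ∎

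**Proof of Theorem A(2).** Let a finite-index subgroup $G_1\le G$ act on a contractible $G_1$-CW-complex of dimension $d$. Take $n\ge\max([G:G_1],d+1)$. The finite-index subgroup given by $(B_n)$ lies in $G_1$, and by Lemma 6.1 it fixes a point. So some stabiliser has finite index in $G$.

Recall that $\mathbf H\mathfrak F=\bigcup_\alpha\mathbf H_\alpha\mathfrak F$. Here $\mathbf H_0\mathfrak F$ is the class of finite groups, and a group in $\mathbf H_\alpha\mathfrak F$ with $\alpha>0$ acts on a finite-dimensional contractible complex with stabilisers in earlier classes. Suppose $G\in\mathbf H\mathfrak F$. Let $\alpha$ be least such that $\mathbf H_\alpha\mathfrak F$ contains a finite-index subgroup of $G$. Then $\alpha>0$, and the previous paragraph contradicts minimality.

Virtually cyclic groups lie in $\mathbf H\mathfrak F$, so the statement about classifying spaces follows. ∎

## 7. Homological dimensions

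Let $Z$ be the realisation of the poset of nonempty finite subsets of $G$. Its stabilisers are finite. The fixed poset of a finite subgroup is nonempty and directed, hence contractible. So $Z$ is a model for $\underline EG$. The subsets of diameter at most $n$ span a cocompact subcomplex $Z_n$, and $Z=\bigcup Z_n$.

**Lemma 7.1.** *Let $n'\ge n$, and let $\Omega$ be as in $(A_{n'})$. For large $m$, the composite*
$$Z_n\times\Omega\xrightarrow{\ \pi\ }Z_n\hookrightarrow Z_m$$
*factors up to $G$-homotopy through a $G$-CW-complex of dimension at most one.*

*Proof.* Fix $\omega\in\Omega$ and the corresponding set $U$. Let $T_\omega$ be the graph whose vertices are the $S_{n'}$-components of $U$ and of $G\smallsetminus U$. Join two components when they are at distance at most $n'$. The group $G_\omega$ acts on $T_\omega$ cocompactly, without inversions, and with finite stabilisers.

A subset of diameter at most $n$ meets at most one component of $U$ and at most one of its complement. It thus determines a vertex or an edge of $T_\omega$. This order-preserving assignment gives a $G_\omega$-map $Z_n\to T_\omega$. Choosing one $\omega$ in each orbit, we obtain a $G$-map
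$$Z_n\times\Omega\cong\coprod_\omega G\times_{G_\omega}Z_n\longrightarrow T=\coprod_\omega G\times_{G_\omega}T_\omega .$$
By the universal property of $Z$, there is a $G$-map $T\to Z$, and the two maps $Z_n\times\Omega\to Z$ are $G$-homotopic. By cocompactness, the map from $T$ and the homotopy both land in some $Z_m$. ∎

A *Mackey functor* $M$ assigns an abelian group to each $G$-set with finite stabilisers and finitely many orbits. It takes disjoint unions to direct sums. Each $G$-map $\pi$ induces a contravariant map $\pi^*$ and a covariant map $\pi_*$, and these satisfy the base change formula for pullback squares.

For finite $P\le G$, the group $M(G/P)$ is a module over the Burnside ring of $P$. A finite $P$-set $E$ acts as $\pi_*\pi^*$, where $\pi:G\times_PE\to G/P$. We write $H^*_G(-;M)$ for Bredon cohomology.

**Proposition 7.2.** $\operatorname{cd}_{\mathcal M}G\le2$ *and* $\operatorname{hd}_{\mathbb Q}G\le1$.

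*Proof.* Fix $M$ and $n$. Take $n'\ge n$ larger than the order of every cell stabiliser in $Z_n$. Let $q$ and $\Omega$ come from $(A_{n'})$. By base change, the projection $\pi:Z_n\times\Omega\to Z_n$ induces a map $\pi_*$ of Bredon cochain complexes, as well as $\pi^*$. Put $\mu=\pi_*\pi^*$.

Consider the summand $M(G/P)$ belonging to an orbit of cells. On it, $\mu$ is multiplication by the class of $\Omega$ in the Burnside ring of $P$. Every subgroup $P'\le P$ has order prime to $q$, so by averaging $\Omega^{P'}$ is a nonempty affine subspace. Hence $|\Omega^{P'}|=q^i$ for some $0\le i\le\dim\Omega$. The fixed point counts embed the Burnside ring in a product of copies of $\mathbb Z$. Therefore
$$\prod_{i=0}^{\dim\Omega}(\mu-q^i)=0 .$$
It follows that every class in $H^j_G(Z_n;M)$ that is killed by $\pi^*$ is killed by a power of $q$.

Now let $j\ge2$. By Lemma 7.1, for large $m$ the image of
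$$H^j_G(Z_m;M)\to H^j_G(Z_n;M)\tag{2}$$
is killed by $\pi^*$, and so by a power of $q$. Repeating the argument with $n'>q$ gives the same conclusion for a different prime. So (2) is zero for large $m$.

For $j\ge2$, both $\varprojlim$ and $\varprojlim^1$ of the system $H^j_G(Z_n;M)$ therefore vanish. Milnor's exact sequence gives $H^j_G(Z;M)=0$ for $j\ge3$. This proves the first bound.

Let $V$ be a $\mathbb QG$-module. The complex $C_*(Z;\mathbb Q)$ is a projective resolution of $\mathbb Q$, so
$$H_j(G;V)=\varinjlim_n H_j\big(C_*(Z_n;\mathbb Q)\otimes_{G}V\big).$$
On rational chains, $\pi$ has the equivariant section $\sigma\mapsto|\Omega|^{-1}\sum_\omega(\sigma,\omega)$. By Lemma 7.1, for $j\ge2$ every term of this system maps to zero in a later term. Hence $H_j(G;V)=0$ for $j\ge2$. ∎

The next lemma is standard. We include a proof for completeness.

**Lemma 7.3.** *Every group $Q$ with $\operatorname{cd}_{\mathcal M}Q\le d<\infty$ is of type $\Phi$.*

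*Proof.* Let $C_*=C_*(\underline EQ)$ and $B=\partial C_{d+1}$. The assignment $E\mapsto\operatorname{Hom}_Q(\mathbb Z[E],B)$ is a Mackey functor. So the cocycle $\partial:C_{d+1}\to B$ is a coboundary, which means that $C_d$ retracts onto $B$. Thus
$$0\to C_d/B\to C_{d-1}\to\dots\to C_0\to\mathbb Z\to0$$
is a $\mathbb Z$-split resolution by summands of permutation modules with finite stabilisers.

Suppose that $V$ has finite projective dimension over each finite subgroup $P$. That dimension is at most $1$, so each $\mathbb Z[Q/P]\otimes V\cong\operatorname{Ind}_P^QV$ has projective dimension at most $1$. Tensoring the resolution with $V$ gives $\operatorname{pd}_{\mathbb ZQ}V\le d+1$. ∎

**Proof of Theorem A(3).** By part 2, $G$ does not act on a tree with finite stabilisers. So $\operatorname{cd}_{\mathbb Q}G\ge2$ by Dunwoody's theorem [Du]. Now apply (1), Proposition 7.2 and Lemma 7.3. ∎

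**Proof of Theorem A(4).** Countable groups satisfy $\operatorname{cd}_{\mathbb Q}\le\operatorname{hd}_{\mathbb Q}+1$. Hence $\operatorname{hd}_{\mathbb Q}G=1$.

Take $Y$ from $(B_2)$. Let $\tilde\Lambda$ be generated by $Y$, subject to finite sets of defining relations for the finite groups $\langle y,y'\rangle\le G$, where $y,y'\in Y$. This group is finitely presented.

If $G$ were a filtered colimit of groups with $\operatorname{cd}_{\mathbb Q}\le1$, then $\tilde\Lambda\to G$ would factor through one of them. That group acts on a tree with finite stabilisers. By Lemma 6.1, $\tilde\Lambda$ fixes a point of the tree, so its image is finite. But its image has finite index in $G$, a contradiction. ∎

## 8. A finitely presented example

**Lemma 8.1.** *Some infinite quotient $G'$ of $\Gamma$ has solvable word problem and satisfies all the $(A_n)$ and $(B_n)$.*

*Proof.* A framed quotient $H$ of $\Gamma$ is specified by finite data, and these data solve its word problem. The framing axioms are decidable. For (F2), this is because the reduced words form a regular language and $p\mapsto u_p$ is computed by a finite-state transducer.

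Suppose that $H$ satisfies $(B_n)$, and satisfies $(A_n)$ with an action factoring through $F$. This has a finite, checkable certificate. The certificate lists $\Omega$, the sets $U$ as subsets of $F$, and $Y$. It also lists finitely many relations of $H$ which show that:

* one component from each of the finitely many orbits of components is finite;
* $\langle Y\rangle$ has finite index;
* the required subsets of $Y$ generate finite $2$-groups.

Any quotient of $\Gamma$ that satisfies these relations, and through which $\Gamma\to F$ factors, then satisfies $(A_n)$ and $(B_n)$.

Start with $H_1=\Gamma$ and $\rho_1=1$. Suppose we have $H_n$, with finite group $F_n$, and $\rho_n$. Search for a framed quotient $H_{n+1}$ of $\Gamma$, with a certificate for $(A_n)$ and $(B_n)$, such that:

* $\Gamma\to F_n$ factors through $F_{n+1}$;
* $H_{n+1}$ and $H_n$ have the same relations of length at most $\rho_n$.

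The search terminates, by Proposition 5.1 with parameter $\max(n,\rho_n)$. Choose $\rho_{n+1}>\rho_n$ larger than the lengths of the relations in the certificate.

Let $G'$ be the quotient of $\Gamma$ by the elements that are trivial in $H_n$ for all large $n$. A word of length at most $\rho_n$ is trivial in $G'$ exactly when it is trivial in $H_n$. So $G'$ has solvable word problem. It maps onto every $F_n$ and satisfies the relations of every certificate. If it were finite, its defining relations would hold in some $H_n$, which is impossible. ∎

**Proof of Theorem B.** By Sections 6 and 7, $G'\notin\mathbf H\mathfrak F$ and $\operatorname{cd}_{\mathcal M}G'\le2$. Write $G'=E/R$ with $E$ free of rank two, and let $\mathcal D=E*_RE$ be the double.

Since the word problem is solvable, $R$ has a recursive Schreier basis. Identifying the two copies of each basis element gives a recursive presentation of $\mathcal D$. Its presentation complex is aspherical, being homotopy equivalent to a graph of graphs with $\pi_1$-injective edge maps.

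Sapir's theorem [Sa] states that a finitely generated group with an aspherical recursive presentation complex embeds in a group with a finite aspherical presentation complex. Let $\mathcal K\supseteq\mathcal D$ be such a group.

We now use Higman's rope trick. Let $\theta:\mathcal D\to G'$ be the quotient map on the first copy of $E$ and trivial on the second. Form the HNN extension
$$\Pi=\big\langle\, \mathcal K\times G',\ t\ \big|\ t(g,1)t^{-1}=(g,\theta(g))\ \text{ for } g\in\mathcal D\,\big\rangle .$$
It suffices to impose the $t$-relations on the four generators of $\mathcal D$. For $r\in R$, the two copies of $r$ are equal in $\mathcal K$. Conjugating this equation by $t$ yields the relation $r=1$ among the generators of $G'$. So the relations of $G'$ are redundant, and $\Pi$ is finitely presented. The class $\mathbf H\mathfrak F$ is closed under subgroups and $G'\le\Pi$, so $\Pi\notin\mathbf H\mathfrak F$.

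Suppose a group $Q$ acts on a $Q$-CW-complex $\Sigma$ in which every finite subgroup has contractible fixed set. Then $\Sigma\times\underline EQ$ is a model for $\underline EQ$. Filtering it by the skeleta of $\Sigma$ gives
$$\operatorname{cd}_{\mathcal M}Q\le\sup_\sigma\,(\dim\sigma+\operatorname{cd}_{\mathcal M}Q_\sigma),$$
where $\sigma$ runs over the cells of $\Sigma$.

Applied to the universal cover of the presentation complex of $\mathcal K$, this gives $\operatorname{cd}_{\mathcal M}(\mathcal K\times G')\le4$. Applied to the Bass–Serre tree of $\Pi$, it gives $\operatorname{cd}_{\mathcal M}\Pi\le\max(4,1+2)=4$. By Lemma 7.3, $\Pi$ is of type $\Phi$. ∎
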